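\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{stheorem}{Sample Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\UH}{\mathbb{H}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Fluctuations at all scales for standard Young tableaux of arbitrary shape}
\author{Claude}
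\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the height function of a uniformly random standard Young tableau with no assumption on its shape. At every point we couple it with an explicit Gaussian variable, up to an error whose $L^2$ norm is bounded by an absolute constant. We further prove that its fluctuations are locally tight in every negative Sobolev space, identify all subsequential limits as variants of the Gaussian Free Field, and find the leading order of their maximum. The same results hold for the tableaux induced by extreme characters of $S_\infty$. As applications, we show that (i) the uniform distance from a rescaled Plancherel diagram to its limit shape is asymptotic to $\ln n/(\pi\sqrt n)$, (ii) a fixed extreme character produces a partially conditioned Gaussian Free Field, and (iii) bulk entries of a tableau of any shape are Gaussian on the scale $\sqrt{n\ln n}$.
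\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Logan and Shepp \cite{LS} and Vershik and Kerov \cite{VK77} discovered that a large Plancherel distributed Young diagram is close to a deterministic curve. Kerov's central limit theorem (CLT) \cite{IO} describes the fluctuations around this curve. A standard Young tableau is an increasing sequence of diagrams, so it defines a surface. This surface is encoded by the \textbf{height function} $\HH(x,k)$, the number of boxes on the $x$th diagonal whose entry is at most $k$. For a uniformly random tableau of a given shape, the law of large numbers (LLN) for $\HH$ goes back to Biane \cite{Bi98} and to Pittel and Romik \cite{PR}. Recently, Raposo \cite{Ra25} proved a multilevel CLT and identified the fluctuations with a conditioned Gaussian Free Field (GFF).

That theorem concerns the integrals of $\HH$ against polynomials at finitely many times, and it assumes that all moments of the rescaled shape converge. It does not say whether the fluctuations converge as random distributions, how a single entry of the tableau fluctuates, or how far the surface strays from its mean. We answer these three questions, and we remove the hypothesis on the shape. The following is an informal version of our results.

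\begin{stheorem}[Theorems \ref{ThmPoint}, \ref{ThmField} and \ref{ThmMax}]
Let $\HH$ be the height function of a uniformly random standard Young tableau of an arbitrary shape $\lambda\vdash n$.
\begin{enumerate}
\item For all $x$ and $k$ there are explicit numbers $\HH^\circ(x,k)$ and $\sigma(x,k)$, and a coupling with a standard Gaussian variable $\mathcal N$, such that
\[
\big\|\HH(x,k)-\HH^\circ(x,k)-\sigma(x,k)\mathcal N\big\|_2\le C .
\]
The constant $C$ does not depend on $n$, $\lambda$, $x$ or $k$.
\item If the rescaled shapes converge pointwise, then $\sqrt\pi\,[\HH(\sqrt nx,nt)-\E\HH(\sqrt nx,nt)]$ converges to an explicit Gaussian field. The convergence is uniform in $t\in[0,1]$ and holds in every local Sobolev space of negative order in $x$.
\item If moreover the limit shape is not empty, then in probability
\[
\frac1{\ln n}\max_{x,k}|\HH(x,k)-\E\HH(x,k)|\to\frac1{\sqrt2\,\pi}.
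\]
\end{enumerate}
\end{stheorem}

An error of order one in (1) is unavoidable, because $\HH$ is integer valued on $\Z$. The range of Sobolev exponents in (2) is optimal, because the limit field is not a function. Every sequence of shapes has a subsequence to which (2) applies.

Our proofs remove the boxes of the tableau one at a time, starting from the largest entry. The Stieltjes transform of $\HH$ then solves a noisy complex Burgers equation, and along characteristics its fluctuation is a martingale plus a quadratic error. This strategy is borrowed from the study of Dyson Brownian motion \cite{HL}. The difficulty is that an arbitrary shape has edges, cusps, long rows and frozen regions at all scales, while (1) leaves no room for a logarithmic loss. Two ingredients deal with this. First, a single parameter $\eps_k(z)$ controls all errors of the expansion, and its inverse controls the cost of passing from $z$ to the real line. Second, we show that the best constant $A$ in a sub-Gaussian local law satisfies $A\le C\ln(eA)$, so that it is bounded.

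We do not treat skew shapes, and we obtain only the leading order of the maximum. The characterization of the moment CLT by Young generating functions in \cite{Ra25} is a statement of a different kind, which we neither use nor reprove.

\subsection{Previous work on the subject}
\begin{itemize}
\item \textbf{Moment methods.} Gaussian fluctuations of polynomial statistics were proved at one level by Ivanov and Olshanski \cite{IO} and \'Sniady \cite{Sn}, and at several levels by Raposo \cite{Ra25}. The last paper is the closest to ours. For the Plancherel measure at one level, Fulman \cite{Fu26} recently extended Kerov's CLT to continuous test functions. Raposo \cite{Ra26} introduced partially conditioned GFFs and obtained them from Wigner matrices.

\item \textbf{Determinantal methods.} Bogachev and Su \cite{BS} proved a pointwise CLT with logarithmic variance for the Plancherel measure. Marchal \cite{Ma} related rectangular tableaux to the Jacobi ensemble and studied their boundary entries. The kernel of Gorin and Rahman \cite{GR} for Poissonized tableaux was used in \cite{BBFM} to find scaling and local limits for dilations of a fixed diagram.

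\item \textbf{Dynamical methods.} Burgers' equation for growing diagrams is due to Kerov \cite{Ke99}, and martingales on the Young graph were used by Fulman \cite{Fu06}. Huang and Landon \cite{HL} used characteristics to prove rigidity and a mesoscopic CLT for Dyson Brownian motion; see \cite{AH} for the edge with general initial data. Global CLTs for discrete dynamics were obtained in \cite{Hu,GH}. The relation between free convolution powers and free Brownian motion, which underlies our formula for $\HH^\circ$, appears in \cite{BN}.

\item \textbf{Optimal rigidity for random matrices.} A sub-Gaussian local law for $\beta$-ensembles was proved by Bourgade, Mody and Pain \cite{BMP}. The maximal deviation of the eigenvalue counting function was found in \cite{ABB,CFLW,BLZ}. Our lower bound on the maximum follows Kistler's multiscale second moment method \cite{Ki}, as does \cite{ABB}.
\end{itemize}

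\subsection{Organization of the article}
Section \ref{SecMain} states the main results and section \ref{SecApp} their applications. Section \ref{SecExp} develops the expansion along characteristics. The local LLN is proved in section \ref{SecLLN}, the CLTs in section \ref{SecCLT}, and the asymptotics of the maximum in section \ref{SecMax}. The applications are proved in section \ref{SecProofApp}.

\section{Main results}\label{SecMain}

\subsection{Preliminaries}
We write $\UH$ for the upper half plane and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. Logarithms are principal. The Stieltjes transform of a measure $\nu$ is $\int\nu(dy)/(z-y)$.

Let $T$ be a standard Young tableau of size $N\le\infty$, and let $\lambda^k$ be the diagram formed by its entries $1,\dots,k$. The content $c(\square)$ of a box is its column index minus its row index, and $y_k$ denotes the content of the box with entry $k$. Writing $\lambda^k(x)$ for the boundary of $\lambda^k$ in Russian notation, set
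\[
\HH(x,k):=\frac{\lambda^k(x)-|x|}{2}=\sum_{j\le k}(1-|x-y_j|)_+,\qquad L_k(z):=\int_\R\frac{\HH(x,k)}{z-x}\,dx .
\]
The co-transition measure $\nu_k$ gives mass $\dim(\lambda^k\setminus\square)/\dim(\lambda^k)$ to the content of each removable box $\square$. Its Stieltjes transform $g_k$ satisfies Kerov's identity \cite{Ke93,Ke00}
\begin{equation}\label{EqKerov}
F_k(z):=z-kg_k(z)=z\prod_{\square\in\lambda^k}\Big(1-\frac1{(z-c(\square))^2}\Big)=z\exp L_k'(z).
\end{equation}
The function $F_k$ maps $\UH$ to $\UH$, and $1/F_k$ is the Stieltjes transform of Kerov's transition measure.

\begin{definition}
An \textbf{extreme random tableau} $T$ of size $N$ and its \textbf{drift measure} $\tau$ are one of the following.
\begin{enumerate}
\item $N<\infty$, $T$ is uniform among the standard tableaux of a deterministic shape $\lambda\vdash N$, and $\tau$ is the law of $y_N/N$.
\item $N=\infty$, $T$ has the central law attached to the extreme character of $S_\infty$ with Thoma parameters $(\alpha,\beta)$, and $\tau=\gamma\delta_0+\sum_i\alpha_i\delta_{\alpha_i}+\sum_i\beta_i\delta_{-\beta_i}$, where $\gamma=1-\sum_i(\alpha_i+\beta_i)$.
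\end{enumerate}
\end{definition}

In both cases $\tau$ is a probability measure on $[-1,1]$. The deterministic counterpart of $\HH$ is built from $\tau$ by means of the following result.

\begin{theorem}[Biane \cite{Bi97}]\label{ThmBiane}
Let $\tau$ be a finite positive measure on $\R$ with Stieltjes transform $G$, and let $r>0$. The map $w\mapsto w+rG(w)$ is a conformal bijection from $\{w\in\UH: r\int|w-s|^{-2}\tau(ds)<1\}$ onto $\UH$, and it extends to a homeomorphism of the closures. The composition of $G$ with the inverse map is the Stieltjes transform of a measure with a continuous density and the same mass as $\tau$. If this mass is $1$, the measure is the free convolution of $\tau$ with the semicircle law of variance $r$.
\end{theorem}

Let $G$ be the Stieltjes transform of the drift measure. For real $0<t\le N$ put
\[
r_t:=\frac1t-\frac1N,\qquad Z_t(w):=t\big(w+r_tG(w)\big),\qquad \Omega_t:=\{w\in\UH:\Im Z_t(w)>0\}.
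\]
The domains $\Omega_t$ increase with $t$, and $Z_t$ has an inverse $w_t:\overline\UH\to\overline{\Omega_t}$. The function $g_t^\circ:=G(w_t)/t$ is the Stieltjes transform of a probability measure $\nu_t^\circ$. It is the free convolution of the dilation of $\tau$ by $t$ with the semicircle law of variance $t(1-t/N)$, and for $t<N$ its density is
\[
\varrho_t(x)=\frac{\Im w_t(x)}{\pi(1-t/N)} .
\]
We define
\[
\HH^\circ(x,t):=\int_0^t\varrho_s(x)\,ds\qquad\text{and}\qquad F_t^\circ(z):=z-tg_t^\circ(z).
\]

\subsection{Local law of large numbers}
All our results rest on the following estimate, which holds on the whole upper half plane.

\begin{theorem}\label{ThmLLN}
There is an absolute constant $C$ such that for every extreme random tableau, every integer $1\le k\le N$, every $z\in\UH$ and every $p\ge2$,
\[
\big\|\ln F_k(z)-\ln F_k^\circ(z)\big\|_p\le\frac{C\sqrt p}{\Im z}.
\]
\end{theorem}

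\subsection{Pointwise central limit theorem}
For $z=x+i\eta\in\UH$ define
\begin{equation}\label{EqEps}
\eps_k(z):=\frac1\eta\bigg(1+\Big(1-\frac kN\Big)\frac{|F_k^\circ(z)|}{k\,\Im w_k(z)}\bigg).
\end{equation}
This continuous function tends to $\infty$ as $\eta\to0$ and to $0$ as $\eta\to\infty$.

\begin{theorem}\label{ThmPoint}
There are absolute constants $\eps_0,C>0$ with the following property. Consider any extreme random tableau, any integer $1\le k\le N$ and any $x\in\R$. Let $z=x+i\eta$ be the lowest point above $x$ with $\eps_k(z)=\eps_0$, and define $\sigma=\sigma(x,k)\ge0$ by
\[
\sigma^2:=\frac1{2\pi^2}\ln\frac{\Im w_k(z)}{\eta\,|w_k'(z)|}.
\]
Then $\sigma^2\le\frac1{4\pi^2}\ln\big(8+8k(1-k/N)\big)$, and $\HH(x,k)$ can be coupled with a standard Gaussian variable $\mathcal N$ so that
\[
\big\|\HH(x,k)-\HH^\circ(x,k)-\sigma\mathcal N\big\|_2\le C .
\]
\end{theorem}

In particular, $|\E\HH-\HH^\circ|\le C$ and $|\sqrt{\Var\HH}-\sigma|\le C$ at every point. Moreover, along any sequence of shapes and points for which $\Var\HH\to\infty$, the standardized height converges to $\mathcal N$.

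\subsection{Multilevel theorems}
We now look at the first $n$ entries of a tableau on the spatial scale $\sqrt n$.

\begin{definition}
A sequence $T_n$ of extreme random tableaux of sizes $N_n\ge n$ \textbf{has limit} $(\kappa,\hat\tau)$ if $n/N_n\to\kappa$ and the dilations by $\sqrt n$ of their drift measures converge vaguely to $\hat\tau$.
\end{definition}

The measure $\hat\tau$ may have any mass in $[0,1]$, so every sequence has a subsequence with a limit. Define $\hat G$, $\hat r_t$, $\hat Z_t$ and $\hat w_t$ as above, with $(1/\kappa,\hat\tau)$ in place of $(N,\tau)$. The \textbf{liquid region} is
\[
\mathcal D:=\{(x,t)\in\R\times(0,1/\kappa):\hat w_t(x)\in\UH\}.
\]
If $\hat\tau\ne0$, then by Theorem \ref{ThmBiane} it contains points at every time $t\in(0,1/\kappa)$. Let $\mathfrak C$ be the centered generalized Gaussian field whose covariance kernel vanishes outside $\mathcal D\times\mathcal D$, and on $\mathcal D\times\mathcal D$ equals
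\begin{equation}\label{EqKernel}
-\frac1{2\pi}\ln\Big|\frac{w-w'}{w-\overline{w'}}\Big|-\frac{\min(t,t')}{\pi(1-\kappa\min(t,t'))}\,\Im w\,\Im w',\qquad w=\hat w_t(x),\quad w'=\hat w_{t'}(x').
\end{equation}
In the coordinate $-1/w$ this has the form of the kernel of the conditioned GFF of \cite{Ra25}, with $t/(1-\kappa t)$ as the time function.

In the next theorem all functions are interpolated linearly between integer times, and $W^{-s}$ is the $L^2$ Sobolev space of order $-s$.

\begin{theorem}\label{ThmField}
If $T_n$ has limit $(\kappa,\hat\tau)$, then for every $s>0$
\[
\sqrt\pi\big[\HH(\sqrt nx,nt)-\E\HH(\sqrt nx,nt)\big]\to\mathfrak C(x,t)
\]
in law in $C\big([0,1],W^{-s}_{\mathrm{loc}}(\R)\big)$. Furthermore, the integrals in $x$ against finitely many functions of $L^1(\R)\cap L^q(\R)$, $q>1$, at finitely many times, converge jointly in law. Both statements hold with $\HH^\circ$ in place of $\E\HH$.
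\end{theorem}

When the shapes have $O(\sqrt n)$ rows and columns, polynomials may be cut off outside a compact set, and we recover the Gaussian limits of \cite{Ra25} for fixed shapes. For random shapes, a law of large numbers is the only assumption needed to describe the randomness of the filling. The fluctuations of the shape, Gaussian or not, are added to it independently.

\begin{theorem}\label{ThmRandom}
Let $\lambda^n$ be a random partition of $n$, and given $\lambda^n$ let $T_n$ be a uniform tableau of this shape. Assume that the dilation of $\nu_n$ by $n^{-1/2}$ converges vaguely, in probability, to a deterministic measure $\hat\tau$, and take $\kappa=1$.
\begin{enumerate}
\item The conditional law given $\lambda^n$ of $\sqrt\pi\,[\HH-\E(\HH\mid\lambda^n)](\sqrt nx,nt)$ converges in probability to the law of $\mathfrak C$, in the spaces of Theorem \ref{ThmField}.
\item Suppose also that, for some deterministic holomorphic functions $c_n$, the functions $L_n(\sqrt n\,\cdot)-c_n$ converge in law to $\Xi$, locally uniformly on $\UH$. Then there are deterministic $c_{n,t}(z)$ such that
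\[
L_{\lfloor nt\rfloor}(\sqrt nz)-c_{n,t}(z)\to\Xi(\hat w_t(z))+\mathfrak M(z,t),\qquad z\in\UH,\quad t\in(0,1],
\]
in finite dimensional distributions. Here $\mathfrak M$ is the centered Gaussian field with covariance \eqref{EqMcov}, and it is independent of $\Xi$.
\end{enumerate}
\end{theorem}

\subsection{Maximal deviation}
In the next statement $o(1)$ denotes a random variable that tends to $0$ in probability.

\begin{theorem}\label{ThmMax}
For any sequence $T_n$ of extreme random tableaux of sizes $N_n\ge n$, and any integers $k_n\le n$,
\begin{align}
\max_{x\in\R,\ k\le n}|\HH(x,k)-\HH^\circ(x,k)|&\le\Big(\frac1{\sqrt2\,\pi}+o(1)\Big)\ln n,\label{EqMax2}\\
\max_{x\in\R}|\HH(x,k_n)-\HH^\circ(x,k_n)|&\le\Big(\frac1{2\pi}+o(1)\Big)\ln n.\label{EqMax1}
\end{align}
If $T_n$ has limit $(\kappa,\hat\tau)$ with $\hat\tau\neq0$, then \eqref{EqMax2} is an equality. If moreover $k_n/n\to t\in(0,1/\kappa)$, then \eqref{EqMax1} is an equality.
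\end{theorem}

\section{Applications}\label{SecApp}

\subsection{Plancherel growth process}
This is the case $N=\infty$, $\tau=\delta_0$. Let $\Omega$ be the Vershik--Kerov--Logan--Shepp curve, equal to $\frac2\pi(x\arcsin\frac x2+\sqrt{4-x^2})$ on $[-2,2]$ and to $|x|$ elsewhere. We obtain the exact rate of convergence in the limit shape theorem.

\begin{corollary}\label{CorPlancherel}
If $\lambda^n$ has the Plancherel distribution, then $|\E\lambda^n(x)-\sqrt n\,\Omega(x/\sqrt n)|\le C$ for all $n$ and $x$, and
\[
\frac{\sqrt n}{\ln n}\,\max_{x\in\R}\Big|\frac{\lambda^n(\sqrt nx)}{\sqrt n}-\Omega(x)\Big|\to\frac1\pi\qquad\text{in probability.}
\]
\end{corollary}

\subsection{Fluctuations for characters of $S_\infty$}
The Thoma parameters in \cite{Ra25} are of order $n^{-1/2}$. For instance, the Schur--Weyl distribution on $D_n$ letters with $\sqrt n/D_n\to c$ has limit $(0,\delta_c)$. Our theorems also apply to a character that does not depend on $n$, although rows and columns may then grow linearly.

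\begin{corollary}\label{CorThoma}
Let $T_n=T$ be the tableau of a fixed extreme character with $\gamma>0$. Then Theorem \ref{ThmField} and the equalities of Theorem \ref{ThmMax} hold, with $\mathcal D=\{x^2<4\gamma t\}$. In the coordinate $\zeta=\frac x2+i\sqrt{\gamma t-x^2/4}$, the covariance kernel of $\mathfrak C$ is
\[
-\frac1{2\pi}\ln\Big|\frac{\zeta-\zeta'}{\zeta-\overline{\zeta'}}\Big|-\frac{\gamma\min(|\zeta|^2,|\zeta'|^2)}{\pi}\,\Im\frac1\zeta\,\Im\frac1{\zeta'} .
\]
\end{corollary}

This is the partially conditioned GFF $\mathfrak C_{1-\gamma,2}$ of \cite{Ra26}.

\subsection{Random standard Young tableaux of fixed shape}
For tableaux of size $n$, a limit shape in the weakest sense suffices. It may be unbounded, and area may escape to infinity.

\begin{proposition}\label{PropShape}
Let $T_n$ be uniform of a deterministic shape of size $n$. If $n^{-1/2}\HH(\sqrt nx,n)$ converges pointwise to a function $h(x)$, then $T_n$ has a limit $(1,\hat\tau)$. Moreover, $\hat\tau\ne0$ if and only if $h\not\equiv0$.
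\end{proposition}

Our last application concerns individual entries.

\begin{corollary}\label{CorEntry}
Let $T_n$ have limit $(\kappa,\hat\tau)$ and let $(x,t)\in\mathcal D$. Let $\square_n$ be the $h_n$th box on the diagonal $x_n$, where $x_n/\sqrt n\to x$ and $h_n=\HH^\circ(x_n,t_n)$ for real numbers $t_n$ with $t_n/n\to t$. Then its entry satisfies
\[
\frac{T_n(\square_n)-t_n}{\sqrt{n\ln n}}\to\frac{1-\kappa t}{2\,\Im\hat w_t(x)}\,\mathcal N\qquad\text{in law.}
\]
\end{corollary}

\begin{example}
For the square tableaux of \cite{PR} we have $\kappa=1$ and $\hat\tau=\delta_0$. The liquid region is $\{x^2<4t(1-t)\}$, and the standard deviation in Corollary \ref{CorEntry} is $t(1-t)/\sqrt{4t(1-t)-x^2}$.
\end{example}

\section{Expansion along characteristics}\label{SecExp}

Until the end of section \ref{SecPoint}, the constants $C$ and those implied by $O(\cdot)$ are absolute.

\subsection{The characteristics}
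Put $v(w)=w-G(w)/N$, so that $Z_t(w)=G(w)+tv(w)$ and $\Im v(w)\ge\Im w$. Then $V_t:=v(w_t)=F_t^\circ/t$ maps $\UH$ to $\UH$. Let $L_t^\circ=\int_0^tg_s^\circ\,ds$, the Stieltjes transform of $\HH^\circ(\cdot,t)$.

\begin{lemma}\label{LemDet}
We have $\partial_zL_t^\circ=\ln F_t^\circ-\ln z$. For an integer $k\ge1$, the function $\HH^\circ(\cdot,k)$ is $1$-Lipschitz, is supported in $[-3k,3k]$ and has integral $k$. If $N<\infty$, then $L_N^\circ=L_N$.
\end{lemma}

\begin{proof}
Since $V_t(Z_t(w))=v(w)$ does not depend on $t$, we have $\partial_tV_t+V_t\partial_zV_t=0$. Hence $\partial_t\ln F_t^\circ=1/t-\partial_zV_t=\partial_zg_t^\circ$. Integrating from $t=0$, where $F_t^\circ(z)\to z$, gives the first identity. It implies $|\Im\partial_zL_t^\circ|\le\pi$, which gives the Lipschitz bound. The measure $\nu_t^\circ$ has mass $1$ and is supported in $\{|x|\le t+2\sqrt t\}$. Finally $g_N^\circ=g_N$, so $L_N^\circ$ and $L_N$ have the same derivative by \eqref{EqKerov}, and both vanish at infinity.
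\end{proof}

For $z\in\UH$, the point $w_t(z)$ is the only solution of $Z_t(w)=z$ in $\UH$. By Hurwitz's theorem it depends continuously on $(G,1/N,t,z)$. In particular, if $T_n$ has limit $(\kappa,\hat\tau)$, then
\begin{equation}\label{EqScale}
\sqrt n\,w_{nt}(\sqrt nz)\to\hat w_t(z)\quad\text{locally uniformly in }(z,t)\in\UH\times(0,1].
\end{equation}

\begin{lemma}\label{LemApprox}
Let $T$ be an extreme random tableau of infinite size. There are extreme random tableaux of sizes $N\to\infty$ whose drift measures converge weakly to that of $T$. For each fixed $k$, their laws of $(\lambda^1,\dots,\lambda^k)$, their functions $w_k$ (locally uniformly on $\UH$) and their functions $\HH^\circ(\cdot,k)$ (uniformly) converge to those of $T$.
\end{lemma}

\begin{proof}
Take shapes whose $i$th row and column, divided by $N$, tend to $\alpha_i$ and $\beta_i$ for each $i$. By the Vershik--Kerov theorem \cite{VK81}, their normalized characters converge to the Thoma character. This is the convergence of the laws. The empirical measure of $c(\square)/N$ tends to $\gamma\delta_0$ plus the sum of the Lebesgue measures on the intervals $[0,\alpha_i]$ and $[-\beta_i,0]$. So by \eqref{EqKerov},
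\[
G^{(N)}(w)=\frac wN\sum_\square\Big(w-\frac{c(\square)}N\Big)^{-2}+o(1)\to\frac\gamma w+\sum_i\frac{\alpha_i}{w-\alpha_i}+\sum_i\frac{\beta_i}{w+\beta_i}=G(w).
\]
Hence $w_t$, $g_t^\circ$ and $L_k^\circ$ converge. By Lemma \ref{LemDet}, $\HH^\circ(\cdot,k)$ converges uniformly.
\end{proof}

Thus Theorem \ref{ThmLLN} for $N=\infty$ follows from the finite case. So do Theorems \ref{ThmField} and \ref{ThmMax}. Indeed, we may replace each infinite $T_n$ by a finite tableau without changing the limit, while changing the law of the first $n$ steps (in total variation) and $\HH^\circ(\cdot,k)$, $k\le n$, by at most $e^{-n}$. The reduction for Theorem \ref{ThmPoint} is given in its proof. \emph{From now on $N<\infty$.}

We study the differences
\[
\Lambda_k:=L_k-L_k^\circ,\qquad\xi_k:=\Lambda_k'=\ln F_k-\ln F_k^\circ,\qquad u_k:=g_k-g_k^\circ=-V_k\,(e^{\xi_k}-1).
\]
They vanish for $k=N$. Given $k$ and $z=x+i\eta\in\UH$, we always write $w=w_k(z)$, $v=v(w)$ and $\eps=\eps_k(z)$. The \textbf{characteristic} through $(k,z)$ is the line $z_t=Z_t(w)=z+(t-k)v$, $k\le t\le N$. We put $\eta_t=\Im z_t$ and $\omega_t=|v|/\eta_t^2$. Along the characteristic,
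\begin{equation}\label{EqChar}
g_t^\circ(z_t)=\frac{G(w)}t,\qquad F_t^\circ(z_t)=tv,\qquad\frac{\Im v}{\eta_t}=\frac1t+\int\frac{\nu_t^\circ(dy)}{|z_t-y|^2}.
\end{equation}

\begin{lemma}\label{LemEps}
The following bounds hold.
\begin{enumerate}
\item $\sum_{j=k+1}^N\omega_j\le\eps$, and $\eta_j\eps_j(z_j)\le\eta\eps$ for $k\le j\le N$.
\item $1\le\eta\eps\le2/\sin(\arg v)$.
\item On the disc $|\zeta-z|\le\eta/2$, the quantities $|V_k(\zeta)|$ and $\eps_k(\zeta)$ vary by at most an absolute factor.
\item If $|z|\le20k$ and $\eta\ge1$, then $|v|\le21$. If $|z|>10k$, then $|\Lambda_k(z)|+\eta|\xi_k(z)|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By definition, $\eta_j\eps_j(z_j)=1+(1-j/N)|v|/\Im w$. Since $\eta_N=N\Im w$,
\[
\sum_{j=k+1}^N\eta_j^{-2}\le\int_k^N\frac{dt}{\eta_t^2}=\frac{N-k}{\eta\,\eta_N}=\frac{1-k/N}{\eta\,\Im w}.
\]
This proves (1). Item (2) follows from $(1-k/N)\Im v=\Im w-\eta/N$. Item (3) is the Schwarz--Pick lemma for the self-maps $V_k$ and $w_k$ of $\UH$. For (4), use $v=z/k-g_k^\circ(z)$ and the fact that $\HH(\cdot,k)$ and $\HH^\circ(\cdot,k)$ have integral $k$ and support in $[-3k,3k]$.
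\end{proof}

\subsection{Descent to the real line}
The next lemma is deterministic.

\begin{lemma}\label{LemDescent}
Let $z_0=x+i\eta_0\in\UH$ and $B=\eta_0|\xi_k(z_0)|+1/\eps_k(z_0)$. Then $\eta|\xi_k(x+i\eta)|\le CB$ for $0<\eta\le\eta_0$, and
\[
\big|\pi\big(\HH(x,k)-\HH^\circ(x,k)\big)+\Im\Lambda_k(z_0)\big|\le CB .
\]
\end{lemma}

\begin{proof}
Let $F:\UH\to\UH$ be holomorphic and put $\vartheta=\min(\arg F(z_0),\pi-\arg F(z_0))$. Let $\phi$ be whichever of $\ln F$ and $i\pi-\ln F$ has $\Im\phi(z_0)=\vartheta$. Since $0<\Im\phi<\pi$, the Nevanlinna representation gives a function $0\le\rho\le1$ with
\[
\phi(z)-\phi(z_0)=\int\Big(\frac1{s-z}-\frac1{s-z_0}\Big)\rho(s)\,ds,\qquad\eta_0\vartheta=\int\frac{\eta_0^2\rho(s)}{|s-z_0|^2}\,ds .
\]
For $z=x+i\eta$ we have $|s-z|\ge(\eta/\eta_0)|s-z_0|$, so $\eta|\phi(z)-\phi(z_0)|\le\eta_0\vartheta$. Also, with $a=s-x$,
\[
\Big|\Re\int_0^{\eta_0}\Big(\frac1{a-i\eta}-\frac1{a-i\eta_0}\Big)d\eta\Big|=\Big|\arctan\frac{\eta_0}a-\frac{a\eta_0}{a^2+\eta_0^2}\Big|\le\frac{C\eta_0^2}{a^2+\eta_0^2}.
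\]
Hence $|\Re\int_0^{\eta_0}(\phi(x+i\eta)-\phi(z_0))\,d\eta|\le C\eta_0\vartheta$.

Apply both bounds to $F_k^\circ$ and to $F_k$. For the first function, $\eta_0\vartheta\le\pi/\eps_k(z_0)$ by Lemma \ref{LemEps}(2). For the second, $\vartheta$ is larger by at most $|\xi_k(z_0)|$. Subtracting gives both claims, because
\[
\pi\big(\HH(x,k)-\HH^\circ(x,k)\big)+\Im\Lambda_k(z_0)=\Re\int_0^{\eta_0}\xi_k(x+i\eta)\,d\eta .\qedhere
\]
\end{proof}

\subsection{The martingale expansion}
Let $\E_j$ be the conditional expectation given $\lambda^j,\dots,\lambda^N$. Under it, $y_j$ has law $\nu_j$. All our martingales run in the direction of decreasing $j$. For martingale differences $d_j$ we call $\sum_j\E_j|d_j|^2$ the bracket. We use Burkholder's inequality in the form \cite[Theorem 4.1]{Pi}: if $|d_j|\le b$ and $p\ge2$, then
\begin{equation}\label{EqBurk}
\Big\|\sum_jd_j\Big\|_p\le C\sqrt p\,\Big\|\sum_j\E_j|d_j|^2\Big\|_{p/2}^{1/2}+Cpb .
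\end{equation}

Let $\ell(z)=\int(1-|s|)_+(z-s)^{-1}ds$. Then $|\ell(z)|\le1/|\Im z|$, and $\ell(z)=1/z+O(|z|^{-3})$ for $|z|\ge2$. We have
\begin{equation}\label{EqDelta}
\delta_j(z):=\Lambda_{j-1}(z)-\Lambda_j(z)=-\ell(z-y_j)+\int_{j-1}^jg_t^\circ(z)\,dt .
\end{equation}
This is a difference of Stieltjes transforms of probability measures, so $|\delta_j|\le2/\eta$ and $|\delta_j'|\le2/\eta^2$. Define
\[
m_j(z):=\E_j\ell(z-y_j)-\ell(z-y_j),\qquad M_k(z):=\sum_{j=k+1}^Nm_j(z_j).
\]
The function $M_k$ is holomorphic on $\UH$, since $z_j=Z_j(w_k(z))$.

Let $A$ be the smallest number $\ge1$ such that
\begin{equation}\label{EqA}
\|\eta\,\xi_k(z)\|_p\le A\sqrt p\qquad\text{for all }1\le k\le N,\ z\in\UH,\ p\ge2 .
\end{equation}
It is finite, because $\eta|\xi_k(z)|\le\pi\max|\HH-\HH^\circ|$. A priori it depends on the shape. We call $(k,z)$ \textbf{$p$-admissible} if $\eta\ge100A\sqrt p$ and $|v|\le\eta/4$.

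Let $(k,z)$ be $p$-admissible, $j\ge k$ and $|\zeta-z_j|\le\eta_j/2$. Then $\|\xi_j(\zeta)\|_q\le\sqrt{q/p}$ for all $q\ge2$, and expanding the exponential gives $\|e^{|\xi_j(\zeta)|}\|_{2p}\le C$. By H\"older's inequality and Lemma \ref{LemEps}(3),
\begin{equation}\label{EqU}
\|u_j(\zeta)\|_p\le CA\sqrt p\,|v|/\eta_j .
\end{equation}
For $|\zeta-z_j|\le\eta_j/4$, Cauchy's formula gives
\begin{equation}\label{EqCauchy}
\|\xi_j'(\zeta)\|_p\le CA\sqrt p/\eta_j^2,\qquad\|u_j'(\zeta)\|_p\le CA\sqrt p\,\omega_j .
\end{equation}
Finally, $|\Im g_j^\circ(z_j)|\le|v|$ by \eqref{EqChar}, so
\begin{equation}\label{EqThird}
\big\|\E_j|z_j-y_j|^{-3}\big\|_p\le\eta_j^{-2}\|\Im g_j(z_j)\|_p\le C\omega_j .
\end{equation}

\begin{proposition}\label{PropExp}
If $(k,z)$ is $p$-admissible, then $\|\Lambda_k(z)-M_k(z)\|_p\le CA^2p\,(1+|v|)\,\eps$.
\end{proposition}

\begin{proof}
Fix $j>k$. For $j-1\le t\le j$, equation \eqref{EqChar} gives $1/j\le|v|/\eta_j$ and
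\[
g_t^\circ(z_j)=g_t^\circ(z_t)+O(\omega_j)=g_j^\circ(z_j)+O(\omega_j).
\]
Therefore
\[
\delta_j(z_{j-1})=\delta_j(z_j)+O(\omega_j)=m_j(z_j)-u_j(z_j)+O\big(\omega_j+\E_j|z_j-y_j|^{-3}\big).
\]
Write $\xi=\xi_j(z_j)$, so that $-u_j(z_j)=v(e^\xi-1)$. By Taylor's formula,
\[
\Lambda_j(z_{j-1})-\Lambda_j(z_j)=-v\xi+v^2\int_0^1(1-s)\,\xi_j'(z_j-sv)\,ds .
\]
When the last two displays are added, the terms linear in $\xi$ cancel. We have
\[
\|v(e^\xi-1-\xi)\|_p\le|v|\,\|\xi\|_{4p}^2\,\|e^{|\xi|}\|_{2p}\le CA^2p\,\omega_j .
\]
Together with \eqref{EqCauchy} and \eqref{EqThird}, this gives
\[
\|\Lambda_{j-1}(z_{j-1})-\Lambda_j(z_j)-m_j(z_j)\|_p\le CA^2p\,(1+|v|)\,\omega_j .
\]
Now sum over $j$, using $\Lambda_N=0$ and Lemma \ref{LemEps}(1).
\end{proof}

\subsection{Computation of the bracket}
Let each of $w,w'$ belong to $\Omega_t$ or to its complex conjugate. The Cauchy--Schwarz inequality gives
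\begin{equation}\label{EqCS}
r_t|G(w)|^2<1,\qquad r_t\Big|\frac{G(w)-G(w')}{w-w'}\Big|<1 ,
\end{equation}
where divided differences are read as derivatives on the diagonal. In particular,
\begin{equation}\label{EqDens}
|g_t^\circ|\le\big(t(1-t/N)\big)^{-1/2},\qquad\pi\varrho_t\le\big(t(1-t/N)\big)^{-1/2}.
\end{equation}
Define
\[
\mathcal C_t(w,w'):=-\ln\Big(1+r_t\frac{G(w)-G(w')}{w-w'}\Big)-r_tG(w)G(w').
\]
With $z_t=Z_t(w)$, $z_t'=Z_t(w')$ and $v'=v(w')$, equation \eqref{EqChar} gives
\[
J_t:=\int\frac{\nu_t^\circ(dy)}{(z_t-y)(z_t'-y)}=-\frac{G(w)-G(w')}{t(z_t-z_t')}=\frac{v-v'}{z_t-z_t'}-\frac1t .
\]
Hence $\mathcal C_N=0$ and
\begin{equation}\label{EqDerC}
-\partial_t\mathcal C_t(w,w')=J_t-\frac{G(w)G(w')}{t^2}=\Cov_{\nu_t^\circ}\Big(\frac1{z_t-y},\frac1{z_t'-y}\Big),
\end{equation}
where the covariance is bilinear.

\begin{proposition}\label{PropBracket}
Let $(k,z)$ and $(k',z')$ be $p$-admissible, with $k\ge k'$, and mark the data of the second pair with primes. For $j>k$ put
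\[
\mathcal E_j=\E_j[m_j(z_j)m_j(z_j')]-\big(\mathcal C_{j-1}(w,w')-\mathcal C_j(w,w')\big).
\]
\begin{enumerate}
\item If $K^{-1}\le|v/v'|\le K$, then $\sum_j\|\mathcal E_j\|_p\le CKA\sqrt p\,(\eps+\eps')$.
\item If $|v|,|v'|\le21$, then $\sum_j\|\mathcal E_j\|_1\le CA^2$.
\end{enumerate}
The same holds with $z_j'$ and $w'$ replaced by their conjugates.
\end{proposition}

\begin{proof}
The proof does not change under conjugation if $\eta_j'$ denotes $|\Im z_j'|$. Call a term negligible if its $L^p$ norm is at most $CA\sqrt p(\omega_j+\omega_j')$. By \eqref{EqThird}, replacing $\ell(\zeta)$ by $1/\zeta$ costs a negligible term. It turns $\E_j[m_j(z_j)m_j(z'_j)]$ into
\[
J_j-\frac{u_j(z_j)-u_j(z_j')}{z_j-z_j'}-g_j(z_j)g_j(z_j').
\]
The middle term is negligible. This follows from \eqref{EqU} if $|z_j-z_j'|\ge\max(\eta_j,\eta_j')/4$, and from \eqref{EqCauchy} otherwise.

Next, $\partial_tJ_t=-J_t(J_t+2/t)$ and $|J_t|\le1/(\eta_t\eta_t')$. By \eqref{EqChar}, both $|J_t|$ and $1/t$ are at most $(|vv'|/\eta_t\eta_t')^{1/2}$. So $|\partial_tJ_t|\le3\sqrt{\omega_t\omega_t'}$, and $J_j-\int_{j-1}^jJ_t\,dt$ is negligible. By \eqref{EqDerC}, it remains to estimate
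\[
P_j=g_j(z_j)g_j(z_j')-\int_{j-1}^j\frac{G(w)G(w')}{t^2}\,dt .
\]
The derivative of the integrand is at most $2/(t\eta_t\eta_t')\le2\sqrt{\omega_t\omega_t'}$ in absolute value. So, up to a negligible term, $|P_j|\le|u_j(z_j)|/\eta_j'+|u_j(z_j')|/\eta_j$. In case (1), this has $L^p$ norm at most $CKA\sqrt p(\omega_j+\omega_j')$, and Lemma \ref{LemEps}(1) concludes.

In case (2) take $p=2$. Then $\sum_j\|g_j(z_j)\|_2^2\le2r_k|G(w)|^2+CA^2|v|\eps\le CA^2$, and likewise for $z_j'$. By Cauchy--Schwarz and \eqref{EqCS}, $\sum_j\|P_j\|_1\le CA^2$.
\end{proof}

For imaginary parts, the role of $\mathcal C_t$ is played by $\mathcal K_t(w,w'):=\frac12\Re[\mathcal C_t(w,\overline{w'})-\mathcal C_t(w,w')]$, where $w,w'\in\Omega_t$. Explicitly,
\begin{equation}\label{EqK}
\mathcal K_t(w,w')=\frac12\ln\bigg|\frac{z_t-z_t'}{w-w'}\cdot\frac{w-\overline{w'}}{z_t-\overline{z_t'}}\bigg|-r_t\,\Im G(w)\,\Im G(w').
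\end{equation}
The logarithm is nonnegative by the Schwarz--Pick lemma. By \eqref{EqCS}, the last term is at most $1$ in absolute value, $|z_t-z_t'|\le2t|w-w'|$, and $|tw-z_t|\le\sqrt{t(1-t/N)}$. Therefore
\begin{equation}\label{EqKbound}
|\mathcal K_t(w,w')|\le1+\frac12\ln\bigg(2+\frac{4\sqrt{t(1-t/N)}}{|z_t-\overline{z_t'}|}\bigg).
\end{equation}

\section{Local LLN: Proof of Theorem \ref{ThmLLN}}\label{SecLLN}

We show that the constant in \eqref{EqA} satisfies $A\le C\ln(eA)$. We first treat points where $\eps$ is very small. We then follow a characteristic over $O(\ln(eA))$ further dyadic scales, and finally we apply Lemma \ref{LemDescent}.

\begin{lemma}\label{LemStep1}
If $p\ge2$ and $\eps_k(z)\le1/(200A^2\sqrt p)$, then $\|\eta\,\xi_k(z)\|_p\le C\sqrt p$.
\end{lemma}

\begin{proof}
By Lemma \ref{LemEps}(4) we may assume $|z|\le10k$. On the circle $|\zeta-z|=\eta/2$, the pairs $(k,\zeta)$ are $p$-admissible, the numbers $|V_k(\zeta)|\le21$ are mutually comparable, and $\eps_k(\zeta)\le C\eps$. Proposition \ref{PropExp} and Cauchy's formula give
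\[
\|\eta\,\xi_k(z)-\eta M_k'(z)\|_p\le CA^2p\,\eps\le C\sqrt p .
\]
By the same formula, $\eta M_k'(z)$ is a sum of martingale differences bounded by $C/\eta$. By Proposition \ref{PropBracket}(1), its bracket equals $\eta^2\partial_z\partial_{\bar z}\,\mathcal C_k(w_k(z),\overline{w_k(z)})$, up to an error of $L^p$ norm at most $CA\sqrt p\,\eps\le C$. Now
\begin{equation}\label{EqCdiag}
\mathcal C_k(w,\bar w)=\ln(k\,\Im w)-r_k|G(w)|^2-\ln\eta .
\end{equation}
The first two terms are superharmonic in $z$, and $-\eta^2\partial_z\partial_{\bar z}\ln\eta=1/4$. Since the bracket is nonnegative, its $L^p$ norm is at most $C$. As $p/\eta\le\sqrt p$, inequality \eqref{EqBurk} concludes.
\end{proof}

\begin{lemma}\label{LemStep2}
There are absolute constants $K,c_1>0$ such that, for $s\ge2$ and $R=Ks\ln(eA)$,
\[
\Prob\big(\eta|\xi_k(z)|>2R\big)\le3e^{-s^2}\qquad\text{whenever }\eps_k(z)\le c_1/R .
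\]
\end{lemma}

\begin{proof}
We take $K\ge1$ and $c_1\le1/200$, so that $\eta\ge200R$. The constants $C$ below do not depend on $K$ or $c_1$. We may assume $k<N$ and $|z|\le10k$, so that $|v|\le21$. Put
\[
D_j=e^{\xi_j(z_j)}-1=\frac{F_j(z_j)}{jv}-1,\qquad U_j=\eta_jD_j .
\]
Let $j_0$ be the least integer in $(k,N]$ with $\eta_{j_0}\ge A^2\eta$, and let $j_0=N$ if there is none. Then $\eta_{j_0}\le2A^2\eta$. Either $j_0=N$ and $U_{j_0}=0$, or $\eps_{j_0}(z_{j_0})\le\eps/A^2$ by Lemma \ref{LemEps}(1). Lemma \ref{LemStep1} with $p=s^2$ and Markov's inequality give
\begin{equation}\label{EqStart}
\Prob(|U_{j_0}|>Cs)\le e^{-s^2}.
\end{equation}

For $k<j\le j_0$ set
\[
a_j=\E_j\frac1{(z_j-y_j)(z_{j-1}-y_j)},\qquad b_j=\frac1{(z_{j-1}-y_j)^2-1},\qquad q_j=\E_j\frac1{|z_j-y_j|^2}.
\]
By \eqref{EqKerov}, $F_{j-1}(z_{j-1})=(1+b_j)F_j(z_{j-1})$ and $F_j(z_{j-1})=F_j(z_j)-v-jva_j$. This gives the exact recursion
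\begin{equation}\label{EqRec}
D_{j-1}=\frac j{j-1}(D_j-a_j)(1+b_j)+b_j .
\end{equation}
Put $q_j^\circ=\Im v/\eta_j-1/j$, which is nonnegative by \eqref{EqChar}. Taking imaginary parts in \eqref{EqKerov}, and using $\eta_{j-1}=\eta_j-\Im v$, we get
\begin{equation}\label{EqQ}
q_j=q_j^\circ+\frac{\Im(vD_j)}{\eta_j},\qquad 0<\frac{j\,\eta_{j-1}}{(j-1)\eta_j}=1-\frac{j\,q_j^\circ}{j-1}\le1-q_j^\circ .
\end{equation}

Suppose that $|U_j|\le R$. Then $q_j\le q_j^\circ+R\omega_j$ and $q_j\le\min(\eta_j^{-2},2|v|/\eta_j)$. Both $a_j$ and $\E_jb_j$ differ from $\E_j(z_j-y_j)^{-2}$ by at most $Cq_j(|v|/\eta_j+\eta_j^{-2})\le C\omega_j/\eta_j$. The terms $|a_j|/(j-1)$ and $|a_j\E_jb_j|$ are also at most $C\omega_j/\eta_j$. So \eqref{EqRec} and \eqref{EqQ} give
\[
|\E_jU_{j-1}|\le(1-q_j^\circ)(1+q_j^\circ+CR\omega_j)|U_j|+C\omega_j\le|U_j|+CR^2\omega_j .
\]
The cancellation of $q_j^\circ$ here is what makes the loss logarithmic in $A$. Moreover, $d_j=U_{j-1}-\E_jU_{j-1}$ satisfies
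\[
|d_j|\le C/\eta_j,\qquad\E_j|d_j|^2\le Cq_j\le C(\Im v/\eta_j+R\omega_j).
\]

The function $\Psi(U)=\cosh(s|U|)$ is smooth on $\R^2$. Its Hessian is at most $s^2\Psi$, and $\Psi(U+d)\le e^{s|d|}\Psi(U)$. Since $s|d_j|\le C$, Taylor's formula gives, as long as $|U_j|\le R$,
\[
\E_j\Psi(U_{j-1})\le\Psi(\E_jU_{j-1})\big(1+Cs^2\E_j|d_j|^2\big)\le\Psi(U_j)\exp\Big(CsR^2\omega_j+Cs^2\frac{\Im v}{\eta_j}\Big).
\]
Over $k<j\le j_0$ we have $\sum\omega_j\le c_1/R$ and $\sum\Im v/\eta_j\le\ln(2A^2)$. Stop the process when $|U_j|$ first exceeds $R$. Optional stopping and \eqref{EqStart} give
\[
\Prob\Big(\max_{k\le j\le j_0}|U_j|>R\Big)\le e^{-s^2}+2\exp\big(-sR+Cc_1sR+Cs^2\ln(eA)\big).
\]
This is at most $3e^{-s^2}$ if $c_1$ is small and $K$ is large. Finally, suppose $|U_k|\le R$. Then $|D_k|\le1/2$. Since $|\Im\xi_k|<\pi$, we have $\xi_k(z)=\ln(1+D_k)$, and hence $\eta|\xi_k(z)|\le2R$.
\end{proof}

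\begin{proof}[Proof of Theorem \ref{ThmLLN}]
Fix $(k,z)$ and $s\ge2$. If $\eps_k(z)\le c_1/R$, apply Lemma \ref{LemStep2} at $z$. Otherwise there is a point $z_0$ vertically above $z$ with $\eps_k(z_0)=c_1/R$. Apply Lemma \ref{LemStep2} at $z_0$, followed by Lemma \ref{LemDescent}. In both cases
\[
\Prob\big(\eta|\xi_k(z)|>Cs\ln(eA)\big)\le3e^{-s^2}.
\]
Integrating this tail gives $\|\eta\,\xi_k(z)\|_p\le C\sqrt p\ln(eA)$ for all $p\ge2$. By minimality, $A\le C\ln(eA)$. Since $A$ is finite, it is bounded by an absolute constant.
\end{proof}

From now on $A$ is absorbed into the constants.

\section{CLT: Proofs of Theorems \ref{ThmPoint}, \ref{ThmField} and \ref{ThmRandom}}\label{SecCLT}

\subsection{Pointwise central limit theorem}\label{SecPoint}

\begin{proof}[Proof of Theorem \ref{ThmPoint}]
We prove the theorem for $N<\infty$ and for any $z=x+i\eta$ with $\eps_0/2\le\eps_k(z)\le2\eps_0$. The case $N=\infty$ then follows from Lemma \ref{LemApprox}, by passing to the limit with $z$ fixed. We choose $\eps_0$ so small that $\eta\ge1/(2\eps_0)\ge200A$.

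The number $\pi^2\sigma^2$ is the logarithmic term of $\mathcal K_k(w,w)$ in \eqref{EqK}. The estimates that follow that formula give
\[
0\le2\pi^2\sigma^2\le\ln\frac{2k\Im w}{\eta}\le\ln\big(2+2\sqrt{k(1-k/N)}\big),
\]
which implies the stated bound on $\sigma^2$.

Suppose first that $|z|>10k$. Then $|\HH(x,k)-\HH^\circ(x,k)|\le C$ by Lemmas \ref{LemEps}(4) and \ref{LemDescent}. Also $k\Im w\le\eta+k|\Im g_k^\circ(z)|\le2\eta$, so $\sigma\le1$ and any coupling works.

Otherwise $(k,z)$ is $2$-admissible and $|v|\le21$. Lemma \ref{LemDescent}, Theorem \ref{ThmLLN} and Proposition \ref{PropExp} give
\begin{equation}\label{EqHM}
\big\|\HH(x,k)-\HH^\circ(x,k)+\pi^{-1}\Im M_k(z)\big\|_2\le C .
\end{equation}
Put $d_j=-\pi^{-1}\Im m_j(z_j)$. Proposition \ref{PropBracket}(1) gives $\|\sum_j\E_jd_j^2-\sigma^2\|_2\le C$, and \eqref{EqThird} gives $\sum_j\E d_j^4\le C$.

By Skorokhod's embedding for martingales \cite[Theorem A.1]{HH}, we can write $\sum_jd_j=B_\theta$, with $B$ a Brownian motion and $\theta=\sum_j\theta_j$ a stopping time. Given the past, the increment $\theta_j$ has mean $\E_jd_j^2$ and second moment at most $C\E_jd_j^4$. Therefore
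\[
\E(B_\theta-B_{\sigma^2})^2=\E|\theta-\sigma^2|\le C\Big(\sum_j\E d_j^4\Big)^{1/2}+\Big\|\sum_j\E_jd_j^2-\sigma^2\Big\|_1\le C .
\]
Together with \eqref{EqHM}, this proves the theorem with $\sigma\mathcal N=B_{\sigma^2}$.
\end{proof}

\subsection{Multilevel central limit theorem}
From here on constants may depend on fixed parameters, but not on $n$. Put $\Phi_n(x,t)=(\HH-\HH^\circ)(\sqrt nx,nt)$ and $\hat\Lambda_t(z)=\Lambda_{nt}(\sqrt nz)$, interpolated linearly in $t$. Then $\hat\Lambda_t$ is the Stieltjes transform of $\Phi_n(\cdot,t)$, and $\hat\Lambda_0=0$.

\begin{lemma}\label{LemHolder}
There is an absolute constant $C_0$ such that for $p\ge2$, $|x|\le R$, $0<y\le2$ and $t,t'\in[0,1]$,
\[
\|\hat\Lambda_t(x+iy)-\hat\Lambda_{t'}(x+iy)\|_p\le C_{R,p}\min\big(y^{-C_0}|t-t'|^{1/4},\ \ln(3/y)\big).
\]
\end{lemma}

\begin{proof}
The second bound follows from the first one at $y=2$, because $\|\hat\Lambda_t'(x+iy)\|_p\le C\sqrt p/y$ by Theorem \ref{ThmLLN}. For the first bound we may assume that $nt$ and $nt'$ are integers. Let $z=\sqrt n(x+iy)$. Write $a\preceq b$ if $a\le C_{R,p}\,y^{-C_0}b$ for some absolute $C_0$. If $\eta=y\sqrt n\le C_p$, then $n\preceq1$ and the bound follows from $|\delta_j|\le2/\eta$. So we may assume that $\eta$ is large in terms of $p$.

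We first claim that
\begin{equation}\label{EqSmallTime}
\|\Lambda_j(z)\|_p\preceq(j/n)^{1/4},\qquad1\le j\le n .
\end{equation}
We have $|V_j(z)|\le|z|/j+1/\eta\preceq\sqrt n/j$ and $\eta\le j\Im w_j(z)\le\eta+j/\eta$. Hence $\eps_j(z)\preceq n^{-1/2}$. If $(j,z)$ is not $p$-admissible, then $j\preceq1$. In that case, and also if $j\le n^{1/4}$, we use $|\Lambda_j(z)|\le2j/\eta\preceq n^{-1/4}$. In the remaining case, Proposition \ref{PropExp} gives $\|\Lambda_j(z)-M_j(z)\|_p\preceq n^{-1/4}$. By \eqref{EqCdiag} and Proposition \ref{PropBracket}(1), the bracket of $M_j(z)$ has $L^p$ norm $\preceq j/n+n^{-1/2}$. So \eqref{EqBurk} proves the claim.

The claim holds for every $p$ and on the circle of radius $\eta/2$ around $z$. Cauchy's formula then gives
\[
\|u_j(z)\|_p\le|V_j(z)|\,\|\xi_j(z)\|_{2p}\,\|e^{|\xi_j(z)|}\|_{2p}\preceq j^{-3/4}n^{-1/4}.
\]
Since $sg_s^\circ$ is constant along characteristics, $|\partial_sg_s^\circ(z)|\le|V_s(z)|/\eta^2+1/(s\eta)\preceq s^{-1}n^{-1/2}$ for $1\le s\le n$. By \eqref{EqDelta}, it follows that $\|\E_j\delta_j(z)\|_p\preceq j^{-3/4}n^{-1/4}$; for $j=1$ use $|\delta_1|\le2/\eta$. The sum of these terms between $nt$ and $nt'$ is $\preceq|t-t'|^{1/4}$. The martingale differences $\delta_j-\E_j\delta_j$ are $\preceq n^{-1/2}$, so their sum has $L^p$ norm $\preceq|t-t'|^{1/2}$.
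\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmField}]
\emph{Tightness.} Let $0<s<1$, and let $\chi$ be smooth with compact support in a bounded interval $I$. Let $\Phi$ be continuous and compactly supported, with Stieltjes transform $\Lambda$, and put $\Phi^h=-\pi^{-1}\Im\Lambda(\cdot+ih)$. On a horizontal line we have $\|\chi\Lambda'\|_{W^{-1}}\le C\|\Lambda\|_{L^2(I)}$. Interpolating between $W^{-1}$ and $L^2$, and then integrating in the vertical direction, we get
\begin{equation}\label{EqSob}
\|\chi(\Phi-\Phi^h)\|_{W^{-s}}\le C\int_0^hy^{s-1}\Big(\|\Lambda(\cdot+iy)\|_{L^2(I)}+y\|\Lambda'(\cdot+iy)\|_{L^2(I)}\Big)dy .
\end{equation}
The minimum in Lemma \ref{LemHolder} is at most $Cy^{-s/2}|t-t'|^\theta$ for some $\theta>0$ that depends only on $s$. By Cauchy's formula, the same bound holds for $y(\hat\Lambda_t'-\hat\Lambda_{t'}')$ when $y\le1$. So \eqref{EqSob} with $h=1$ gives, for every $p$,
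\[
\Big\|\,\big\|\chi\big(\Phi_n(\cdot,t)-\Phi_n(\cdot,t')\big)\big\|_{W^{-s}}\Big\|_p\le C_p|t-t'|^\theta .
\]
Since $s$ is arbitrary, Kolmogorov's criterion and Rellich's theorem give tightness, with uniform bounds on all moments. The same inequality shows that $\|\chi(\Phi_n-\Phi_n^h)(\cdot,t)\|_{W^{-s}}$ has $L^p$ norm $O(h^{s/2})$, uniformly in $n$.

\emph{Identification of the limit.} Let $(z,t)$ range over a compact subset of $\UH\times(0,1]$. By \eqref{EqScale}, the pairs $(\lfloor nt\rfloor,\sqrt nz)$ are $2$-admissible for large $n$, with $|v|$ and $\eps$ of order $n^{-1/2}$. By Proposition \ref{PropExp}, $\hat\Lambda_t(z)$ is within $O(n^{-1/2})$ in $L^2$ of a sum of martingale differences of size $O(n^{-1/2})$. By Proposition \ref{PropBracket}(1), the joint brackets of these martingales converge in probability to constants. The martingale CLT \cite[Corollary 3.1]{HH} shows that $\hat\Lambda_t(z)$ converges to the centered complex Gaussian field $\mathfrak M(z,t)$ with
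\begin{equation}\label{EqMcov}
\E\,\mathfrak M(z,t)\mathfrak M(z',t')=\hat{\mathcal C}_{\max(t,t')}(w,w'),\qquad\E\,\mathfrak M(z,t)\overline{\mathfrak M(z',t')}=\hat{\mathcal C}_{\max(t,t')}(w,\overline{w'}).
\end{equation}
Here $w=\hat w_t(z)$ and $w'=\hat w_{t'}(z')$, and hats mean that $(1/\kappa,\hat\tau)$ replaces $(N,\tau)$. The estimates are locally uniform, so the argument also applies to the integrals of $\pi\Phi_n^h$ against test functions. Their limiting covariance kernel, for $t\ge t'$, is
\[
\hat{\mathcal K}_t\big(\hat w_t(x+ih),\hat w_{t'}(x'+ih)\big).
\]

It remains to let $h\to0$. If $\kappa t=1$, the kernel is zero. Otherwise put $w=\hat w_t(x)$ and $w'=\hat w_{t'}(x')$. For each $x'$ exclude the one value $x=\Re\hat Z_t(w')$. Since $\hat Z_t(w)=x$ is real, the boundary continuity in Theorem \ref{ThmBiane} shows that the logarithmic term of \eqref{EqK} tends to $\frac12\ln|(w-\overline{w'})/(w-w')|$. On the boundary we have $\hat r_t\Im\hat G(w)=-\Im w$ and $\hat r_{t'}\Im\hat G(w')=-\Im w'$. So the other term tends to $-\Im w\,\Im w'/\hat r_{t'}$. The sum vanishes unless $w,w'\in\UH$, and then it is $\pi$ times \eqref{EqKernel}. By \eqref{EqKbound}, the kernels are bounded in $L^2_{\mathrm{loc}}(\R^2)$ uniformly in $h$, so they converge in $L^1_{\mathrm{loc}}(\R^2)$.

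This proves $\sqrt\pi\,\Phi_n\to\mathfrak C$. The moment bounds give $\E\Phi_n\to0$ in the same spaces, so we may center by $\E\HH$.

\emph{Rough test functions.} Fix $k\le n$. For each $x$ let $z$ be the point of Theorem \ref{ThmPoint}. Put $X(x)=-\pi^{-1}\Im M_k(z)$ if $|z|\le10k$, and $X(x)=0$ otherwise. By section \ref{SecPoint}, $\|\HH(x,k)-\HH^\circ(x,k)-X(x)\|_2\le C$. Proposition \ref{PropBracket}(2) and \eqref{EqKbound} give $|\E X(x)X(x')|\le C\ln(2+\sqrt n/|x-x'|)$. Hence
\[
\Big\|\int f(x)\Phi_n(x,t)\,dx\Big\|_2^2\le C\iint|f(x)f(x')|\ln\Big(2+\frac1{|x-x'|}\Big)dx\,dx'\le C_q\big(\|f\|_{L^1}+\|f\|_{L^q}\big)^2 .
\]
The second statement of the theorem follows by approximating $f$ by smooth compactly supported functions.
\end{proof}

\subsection{Random shapes}

\begin{proof}[Proof of Theorem \ref{ThmRandom}]
Item (1) follows from Theorem \ref{ThmField} by passing to almost surely convergent subsequences.

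For (2), call a deterministic sequence of shapes good if it has limit $(1,\hat\tau)$ and $L_n(\sqrt n\,\cdot)-c_n$ is locally bounded uniformly in $n$. By Skorokhod's representation theorem, we may assume that $(\lambda^n)$ is almost surely good and that the convergence to $\Xi$ is almost sure. Fix one good sequence $(\mu^n)$. We indicate the shape in square brackets and put $\Theta_s=L_s^\circ[\lambda^n]-L_s^\circ[\mu^n]$. The following estimates hold for each good realization of $(\lambda^n)$, locally uniformly in the rescaled variables.

We have $\Theta_n=O(1)$, so $\Theta_n'=O(n^{-1/2})$ by Cauchy's formula. By \eqref{EqKerov}, the rescaled functions $G$ of the two shapes differ by $O(n^{-1/2})$. The same then holds for the rescaled maps $Z_{nt}$, and by \eqref{EqScale} for their inverses. Hence $\Theta_{nt}'=\ln V_{nt}[\lambda^n]-\ln V_{nt}[\mu^n]=O(n^{-1/2})$.

Let $z_s$ be the characteristic of $\mu^n$ through $(k,\sqrt nz)$, where $k=\lfloor nt\rfloor$. Then
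\[
\frac d{ds}\Theta_s(z_s)=-v\big(e^{\Theta_s'(z_s)}-1-\Theta_s'(z_s)\big)=O(n^{-3/2}).
\]
Since $z_n=\sqrt n(\hat w_t(z)+o(1))$, we get $\Theta_k(\sqrt nz)=\Theta_n(\sqrt n\,\hat w_t(z))+o(1)$. Now set
\[
c_{n,t}(z)=L_k^\circ[\mu^n](\sqrt nz)-L_n[\mu^n]\big(\sqrt n\,\hat w_t(z)\big)+c_n(\hat w_t(z)).
\]
Then $L_k^\circ[\lambda^n](\sqrt nz)-c_{n,t}(z)\to\Xi(\hat w_t(z))$ almost surely. By the previous proof, the conditional law of $\Lambda_k(\sqrt nz)$ given $\lambda^n$ converges to the law of $\mathfrak M(z,t)$, jointly for finitely many pairs $(z,t)$. This law does not depend on the shapes, which gives the independence.
\end{proof}

\section{Maximal deviation: Proof of Theorem \ref{ThmMax}}\label{SecMax}

We treat \eqref{EqMax1} and \eqref{EqMax2} together, writing $d=1$ and $d=2$ respectively. Put $S=\sqrt n$. The claim is that the maximum of $\pi|\HH-\HH^\circ|$ is asymptotically $\sqrt d\ln S$. An event has overwhelming probability if its complement has probability $O(n^{-D})$ for every $D$. We use Freedman's inequality \cite{Fr}: a sum $Y$ of real martingale differences bounded by $b$, with bracket $\langle Y\rangle$, satisfies
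\begin{equation}\label{EqFreedman}
\Prob\big(|Y|\ge h,\ \langle Y\rangle\le Q\big)\le2\exp\Big(-\frac{h^2}{2Q+2bh}\Big).
\end{equation}

For a point $a=(x,k)$, let $z^a$ be the lowest point above $x$ with $\eps_k(z^a)=(\ln n)^{-2/3}$. We mark the data of its characteristic with a superscript $a$. If $|z^a|>10k$, then $|\HH(a)-\HH^\circ(a)|\le C(\ln n)^{2/3}$ by Lemmas \ref{LemEps}(4) and \ref{LemDescent}. Otherwise $(k,z^a)$ is $p$-admissible for $p=\ln n$ and large $n$. By Lemma \ref{LemDescent}, Theorem \ref{ThmLLN} and Proposition \ref{PropExp}, the left side of
\begin{equation}\label{EqWop}
\big|\pi\big(\HH(a)-\HH^\circ(a)\big)+\Im M_k(z^a)\big|\le(\ln n)^{3/4}
\end{equation}
has $L^p$ norm $O((\ln n)^{2/3})$. So \eqref{EqWop} holds with overwhelming probability. In the same way, the sum of the errors in Proposition \ref{PropBracket}(1) and the sum of the third moments in \eqref{EqThird} have $L^p$ norm $O((\ln n)^{-1/6})$. They are therefore at most $(\ln n)^{-1/12}$ with overwhelming probability.

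\subsection{Upper bound}
By Theorem \ref{ThmPoint} we may pass freely between $\HH^\circ$ and $\E\HH$. It then suffices to consider integers $|x|<n$.

For fixed $k\le n$, the function $\HH(\cdot,k)$ is $1$-Lipschitz, monotone on each half line, and at most $S$. Choose $O(S)$ integers, including $0$ and $\pm n$, so that $\E\HH$ changes by at most $2$ between consecutive ones. By monotonicity, the maximum of $|\HH-\E\HH|$ is within $2$ of its maximum over these points. For $d=2$, use instead the monotonicity in $k$ for each $x$. This needs at most $\sum_{|x|<n}(\E\HH(x,n)+2)\le5n$ points. In both cases $O(S^d)$ points suffice.

At each of them with $|z^a|\le10k$, the increments of $\Im M_k(z^a)$ are $o(1)$. By \eqref{EqKbound}, its bracket is at most $\frac12\ln S+C$ with overwhelming probability. For fixed $\delta>0$, inequality \eqref{EqFreedman} gives
\[
\Prob\big(|\Im M_k(z^a)|>(\sqrt d+\delta)\ln S\big)\le S^{-(\sqrt d+\delta)^2+o(1)} .
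\]
A union bound and \eqref{EqWop} prove \eqref{EqMax2} and \eqref{EqMax1}.

\subsection{Lower bound}
We first record the behavior of characteristics in the liquid region. The next lemma also holds for $N_n=\infty$.

\begin{lemma}\label{LemBulk}
Let $T_n$ have limit $(\kappa,\hat\tau)$ and let $(x_0,t_0)\in\mathcal D$. The convergence \eqref{EqScale} is uniform on a neighborhood $\mathcal U$ of $(x_0,t_0)$ in $\overline\UH\times\R$. For large $n$ and $(z/S,k/n)\in\mathcal U$ we have
\[
|v|\asymp\Im v\asymp\Im w\asymp1/S,\qquad|Z_k'(w)|\asymp k(1-k/N_n)\asymp n,\qquad\eps_k(z)\asymp1/\Im z .
\]
\end{lemma}

\begin{proof}
The point $w_0=\hat w_{t_0}(x_0)\in\UH$ satisfies $\hat r_{t_0}\int|w_0-s|^{-2}\hat\tau(ds)=1$. Hence
\[
\hat Z_{t_0}'(w_0)=t_0\hat r_{t_0}\int\big(|w_0-s|^{-2}-(w_0-s)^{-2}\big)\hat\tau(ds)
\]
has positive real part. The maps $w\mapsto Z_{nt}(w/S)/S$ converge locally uniformly to $\hat Z_t$. So they have local inverses near $w_0$, which converge uniformly near $(x_0,t_0)$. By uniqueness these inverses agree with the rescaled $w_{nt}$ on $\UH$, and by continuity on $\R$. The estimates follow.
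\end{proof}

Fix $(x_0,t_0)\in\mathcal D$, with $t_0=1/2$ if $d=2$ and $t_0=t$ if $d=1$. Let $\mathcal P$ be the set of points $a=(x_a,k_a)$ such that $x_a\in\Z$, $(x_a/S,k_a/n)$ lies in a small fixed square around $(x_0,t_0)$, and $k_a\in\lceil S\rceil\Z$ (if $d=2$) or $k_a=k_n$ (if $d=1$). Put
\[
\dist(a,b)=1+|x_a-x_b|+|k_a-k_b|/S .
\]
Then $|\mathcal P|\asymp S^d$, and the proportion of pairs with $\dist(a,b)\le h$ is $O((h/S)^d)$. By Lemma \ref{LemBulk}, $\Im z^a\asymp(\ln n)^{2/3}$ and all $|v^a|$ are comparable.

\medskip
\emph{Step 1: decomposition into scales.} Fix an integer $K\ge2$. For $1\le l\le K-1$ let
\[
I_a^l=\{j>k_a:S^{(l-1)/K}<\eta_j^a\le S^{l/K}\},\qquad I_a=\bigcup_lI_a^l .
\]
For $j\in I_a$ we have $j-k_a=o(n)$, so the characteristic stays in the region of Lemma \ref{LemBulk}. For $j>\max(k_a,k_b)$ put
\[
c_j^{ab}=\mathcal K_{j-1}(w^a,w^b)-\mathcal K_j(w^a,w^b)=\int_{j-1}^j\Cov_{\nu_s^\circ}\Big(\Im\frac1{z_s^a-y},\Im\frac1{z_s^b-y}\Big)ds .
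\]
By \eqref{EqK} and Lemma \ref{LemBulk}, $\mathcal K_j(w^a,w^a)=\frac12\ln(S/\eta_j^a)+O(1)$ for $j\in I_a\cup\{k_a\}$. Hence
\begin{equation}\label{EqBlock}
Q_a^l:=\sum_{j\in I_a^l}c_j^{aa}=\frac{\ln S}{2K}+O(\ln\ln n),\qquad\sum_{j>\max I_a}c_j^{aa}=\frac{\ln S}{2K}+O(1).
\end{equation}

Now let $j\in I_a\cap I_b$ and $j-1\le s\le j$. Since $|v|\asymp\Im v\asymp1/S$ for both characteristics, we have $|z_s^a-\overline{z_s^b}|\ge\dist(a,b)/C$. By \eqref{EqDens}, $\varrho_s$ and $|g_s^\circ|$ are $O(1/S)$. The semigroup property of the Poisson kernel gives
\[
\int_\R\Im\frac1{z_s^a-y}\,\Im\frac1{z_s^b-y}\,dy\le\frac{\pi}{|z_s^a-\overline{z_s^b}|}.
\]
Thus $|c_j^{ab}|\le C/(S\dist(a,b))$. There are $O(hS)$ indices $j>k_b$ with $\eta_j^b\le h$, so
\begin{equation}\label{EqCross}
\sum_{j\in I_a\cap I_b,\ \eta_j^b\le h}|c_j^{ab}|\le\frac{Ch}{\dist(a,b)} .
\end{equation}

\medskip
\emph{Step 2: exponential moments.} Let $\mathcal G_j$ be the event that, for all $a,b\in\mathcal P$,
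\[
\sum_{i\ge j,\ i>\max(k_a,k_b)}\Big(\big|\E_i[\Im m_i(z_i^a)\,\Im m_i(z_i^b)]-c_i^{ab}\big|+\E_i|m_i(z_i^a)|^3\Big)\le(\ln n)^{-1/12}.
\]
It is determined by $\lambda^j,\dots,\lambda^N$, and $\mathcal G=\bigcap_j\mathcal G_j$ has overwhelming probability. The variables $\Delta_j^a=-\mathbf 1_{\mathcal G_j}\Im m_j(z_j^a)$ are martingale differences of size $o(1)$.

Let $\theta_j,\theta_j'$ be bounded deterministic real coefficients supported on $I_a$ and $I_b$ respectively. Put $X_j=\theta_j\Delta_j^a+\theta_j'\Delta_j^b$ and $\Gamma_j=\theta_j^2c_j^{aa}+2\theta_j\theta_j'c_j^{ab}+\theta_j'^2c_j^{bb}\ge0$. We claim that, uniformly in $a$ and $b$,
\begin{equation}\label{EqLaplace}
\E\exp\sum_jX_j=\exp\Big(\frac12\sum_j\Gamma_j+o(1)\Big).
\end{equation}
By Taylor's formula, $\sum_j\ln\E_je^{X_j}=\frac12\sum_j\mathbf 1_{\mathcal G_j}\Gamma_j+o(1)$, with a deterministic bound on the error. The variable $W=\prod_j(e^{X_j}/\E_je^{X_j})$ has mean $1$. This gives the upper bound in \eqref{EqLaplace}. By Jensen's inequality, $W\le\exp\sum_jX_j$. So the upper bound with doubled coefficients gives $\E W^2\le n^C$. Hence $\E[W\mathbf 1_{\mathcal G}]\to1$, which gives the lower bound.

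\medskip
\emph{Step 3: the second moment.} Fix $0<\theta<2\sqrt d$. Define
\[
Y_a^l=\sum_{j\in I_a^l}\Delta_j^a,\qquad W_a^l=\exp\Big(\theta Y_a^l-\frac{\theta^2}2Q_a^l\Big),\qquad W_a=\prod_{l=1}^{K-1}W_a^l .
\]
Let $E_a$ be the event that $|Y_a^l-\theta Q_a^l|\le(\ln n)^{2/3}$ for all $l$, and put $\widetilde W_a=W_a\mathbf 1_{E_a}$. By \eqref{EqLaplace}, $\E W_a=1+o(1)$ and
\[
\E\Big[W_a\exp\Big(\pm\frac{Y_a^l-\theta Q_a^l}{\sqrt{\ln n}}\Big)\Big]\le C .
\]
Markov's inequality then gives $\E\widetilde W_a=1+o(1)$.

If $\dist(a,b)\ge S^{1-1/(2K)}$, then \eqref{EqCross} and \eqref{EqLaplace} give $\E\widetilde W_a\widetilde W_b\le\E W_aW_b=1+o(1)$. For any other pair, define $0\le l_0\le K-1$ by $S^{l_0/K}\le\dist(a,b)<S^{(l_0+1)/K}$. By \eqref{EqCross} and \eqref{EqLaplace},
\[
\E\Big[W_a\prod_{l\le l_0}W_b^l\Big]\le C .
\]
On $E_b$, each of the remaining $K-1-l_0$ factors $W_b^l$ is at most $S^{\theta^2/(4K)+o(1)}$, by \eqref{EqBlock}. So the pairs with a given $l_0\le K-2$ contribute at most
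\[
S^{(\theta^2/4-d)(K-1-l_0)/K+o(1)}=o(1)
\]
to the average of $\E\widetilde W_a\widetilde W_b$ over $\mathcal P^2$. The pairs with $l_0=K-1$ contribute $O(S^{-d/(2K)})$. Thus $|\mathcal P|^{-1}\sum_a\widetilde W_a\to1$ in $L^2$. In particular, with probability tending to $1$ some event $E_a$ occurs.

It remains to add the largest scales. By \eqref{EqBlock}, \eqref{EqFreedman} and a union bound, with probability tending to $1$ we have $|\sum_{j>\max I_a}\Im m_j(z_j^a)|\le2K^{-1/2}\ln S$ for all $a\in\mathcal P$. Combining this with $\mathcal G$ and \eqref{EqWop}, we obtain
\[
\max_{a\in\mathcal P}\pi\big(\HH(a)-\HH^\circ(a)\big)\ge\Big(\frac{\theta(K-1)}{2K}-\frac2{\sqrt K}-o(1)\Big)\ln S .
\]
Letting $K\to\infty$ and $\theta\to2\sqrt d$ completes the proof of Theorem \ref{ThmMax}. \qed

\section{Proofs of applications}\label{SecProofApp}

\begin{proof}[Proof of Corollary \ref{CorPlancherel}]
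Here $\nu_n^\circ$ is the semicircle law of variance $n$, so $F_n^\circ=z-ng_n^\circ=1/g_n^\circ$. By Lemma \ref{LemDet}, the continuous diagram $|x|+2\HH^\circ(x,n)$ has this semicircle law as its transition measure. It is therefore $\sqrt n\,\Omega(x/\sqrt n)$, see \cite{Ke93}. Thus $\lambda^n(x)-\sqrt n\,\Omega(x/\sqrt n)=2(\HH-\HH^\circ)(x,n)$. Apply Theorem \ref{ThmPoint}, and Theorem \ref{ThmMax} with $\kappa=0$, $\hat\tau=\delta_0$ and $k_n=n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorThoma}]
The dilations of $\tau$ by $\sqrt n$ converge vaguely to $\gamma\delta_0$. So $\hat Z_t(w)=tw+\gamma/w$, and $\hat w_t(x)$ is nonreal exactly when $x^2<4\gamma t$. In that case $\hat w_t(x)=\zeta/t=\gamma/\bar\zeta$, with $|\zeta|^2=\gamma t$. Substitute this in \eqref{EqKernel}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropShape}]
The functions $n^{-1/2}\HH(\sqrt nx,n)$ are bounded by $1$ and have integral $1$. By dominated convergence, $L_n'(\sqrt nz)\to\psi(z):=-\int h(x)(z-x)^{-2}dx$. By \eqref{EqKerov}, the Stieltjes transforms of the dilated drift measures converge to $z(1-e^{\psi(z)})$. This implies vague convergence. The limit vanishes if and only if $\psi\equiv0$. Since $h$ is continuous and integrable, this happens if and only if $h\equiv0$.
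\end{proof}

\begin{proof}[Proof of Corollary \ref{CorEntry}]
Fix $a\in\R$ and let $k=\lfloor t_n+a\sqrt{n\ln n}\rfloor$. Then $T_n(\square_n)\le k$ if and only if $\HH(x_n,k)\ge h_n$. By Lemma \ref{LemBulk}, the point $z$ of Theorem \ref{ThmPoint} has $\eta\asymp1$, and $\sigma(x_n,k)^2=\frac1{4\pi^2}\ln n+O(1)$. The same lemma gives
\[
\HH^\circ(x_n,k)-h_n=\int_{t_n}^k\varrho_s(x_n)\,ds=\Big(\frac{a\,\Im\hat w_t(x)}{\pi(1-\kappa t)}+o(1)\Big)\sqrt{\ln n}.
\]
By Theorem \ref{ThmPoint}, $\Prob(T_n(\square_n)\le k)\to\Prob\big(\mathcal N\le2a\,\Im\hat w_t(x)/(1-\kappa t)\big)$.
\end{proof}

\end{document}
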